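\documentclass[11pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mgbar}{\overline{\mathcal{M}}_g}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[]{The Kodaira dimension of large subvarieties of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10, Secondary 14E08, 14D06, 14H51}
\keywords{moduli of curves, rational locus, general type, Gaussian map, slope}

\begin{abstract}
For large $g$, all subvarieties of $\mathcal{M}_g$ of codimension less than $g/4$ are shown to be of general type.
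Hence a rational locus in $\mathcal{M}_g$ has dimension at most $11g/4-3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A variety is of \textit{general type} if the canonical divisor of a smooth projective model is big.
By the work of Harris, Mumford and Eisenbud (\cite{H-M}, \cite{E-H}), the moduli space $\Mg$ has this property for $g\geq24$.
Nevertheless it contains large rational subvarieties.
The trigonal locus, of dimension $2g+1$, is rational \cite{Ma1}, and so are many tetragonal loci \cite{Ma2}.
The pentagonal locus, of dimension $2g+5$, is unirational \cite{A-C}.
Ma \cite{Ma1} asks whether larger rational loci exist.
Castorena and Ciliberto \cite{C-C}, following Schreyer, ask for the maximal dimension of a uniruled or unirational subvariety.
In the same spirit, Farkas \cite[Question 4.5]{Fa1} asks for an analogue of Weissauer's theorem \cite{We}
that subvarieties of $\mathcal{A}_g$ of codimension $\leq g-13$ are of general type.
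He has recently shown \cite[Corollary 1.4]{Fa2} that, for $g\geq1250$,
a subvariety of $\Mg$ of codimension $\leq(g-1)/1250$ is not uniruled.
We prove the following.

\begin{maintheorem}
Let $g\geq10^9$.
Every irreducible subvariety of $\Mg$ of codimension less than $g/4$ is of general type.
In particular, a uniruled subvariety of $\Mg$, and a fortiori a rational one, has dimension at most $11g/4-3$.
\end{maintheorem}

Here $\Mg$ is the coarse moduli space, and nothing is assumed about the singularities or the position of the subvariety.
For instance, the theorem covers the $d$-gonal locus for $d\geq3g/8+2$ and, by \cite{St},
every component of a Brill--Noether locus with $-g/4<\rho<0$.

We expect the maximal dimension of a uniruled subvariety to be $2g+O(1)$, and we do not prove this.
One of the two ingredients of our proof, however, does work down to dimension $2g$.
The difficulty in passing from $\Mg$ to a subvariety is that the subvariety may lie in all the known effective divisors of small slope.
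We construct divisors of slope close to $6$ which avoid a prescribed curve.
Write $\kappa=12\lambda-\delta$.

\begin{theorem}\label{slope}
Let $C$ be a smooth curve of genus $g\geq3$ and gonality $d$ whose Jacobian has Picard number $1$.
For every rational number $\eta>12/\sqrt{d}+48/d$, the class $(1+\eta)\kappa-\delta$ on $\Mgbar$
is represented by an effective $\Q$-divisor whose support does not contain $[C]$.
\end{theorem}

This class is proportional to $a\lambda-\delta$ with $a<6+3\eta$.
Together with Lemma \ref{very general} below, the theorem shows that every subvariety of dimension $2g+m$
is not contained in some effective divisor of slope $6+O(m^{-1/2})$, uniformly in $g$.
It also gives the inequality $\kappa\geq(6-O(d^{-1/2}))\lambda$ for every semistable fibration having $C$ as a fiber.
A bound increasing with the gonality has long been expected under some generality assumption (see \cite{B-S}).
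Lefschetz pencils on $K3$ surfaces show that the number $6$ is optimal here.
Divisors of much smaller slope exist by Bakker and Grushevsky \cite{B-G}, but we do not know how to locate their base loci.

Theorem \ref{slope} comes from the higher Gaussian maps of Wahl \cite{Wa}.
We restrict $\omega^m\boxtimes\omega^m$ to a neighborhood of the diagonal whose order is much larger than $m$,
and take the determinant of the direct image, in the manner of Cornalba and Harris \cite{C-H}.
No Brill--Noether theory is needed.

To deduce the main theorem, we estimate the canonical class of the subvariety on moving curves.
Its conormal bundle consists of quadratic differentials which vanish at the nodes of the general singular fibers.
The second ingredient is an upper bound for the degree of such a bundle, obtained by Xiao's method \cite{Xi}.
This is the step that produces the constant $1/4$.
As in \cite{H-M} and \cite{Fa2}, curves with automorphisms require separate care.
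We handle them on normal crossing models, with local invariants of the kind used by Tan \cite{Ta}.

Theorem \ref{slope} is proved in \S\ref{sec:divisor}.
We study singular fibers in \S\ref{sec:fiber} and bound the conormal bundle in \S\ref{sec:conormal}.
These results are combined in \S\ref{sec:proof}.

The ground field is $\C$.
Divisor classes and families refer to the stack $\Mgbar$.
We use the following standard facts from \cite{ACG}.
The class $\kappa$ is ample.
The relative dualizing sheaf $\omega$ of a family $\pi$ of stable curves over a projective base is nef.
We have $c_1(\pi_*\omega^n)=\lambda+\binom{n}{2}\kappa$ for $n\geq1$.
Finally, $\Mgbar$ is finitely covered by a smooth projective variety.

\section{Divisors of slope close to six}\label{sec:divisor}

\subsection{Curves in a large family}

The last assertion of the next lemma is known (see \cite{Pi}, \cite{CGT}); we include the short argument.

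\begin{lemma}\label{very general}
Let $Z\subset\Mg$ be irreducible with $\dim Z\geq2g$, and let $[C]\in Z$ be very general.
Then $C$ has no nontrivial automorphism, its gonality is at least $(\dim Z-2g+5)/2$, and its Jacobian has Picard number $1$.
\end{lemma}

\begin{proof}
Curves with automorphisms form a locus of dimension $2g-1$, and curves of gonality $\leq d$ a locus of dimension $\leq2g+2d-5$.

Suppose that the Picard number is larger than $1$.
Then the Jacobian has a non-scalar Rosati-symmetric endomorphism, which extends over a neighborhood of $[C]$ in $Z$.
Its real eigenspaces split the variation of Hodge structure $H^1$ into two nonzero summands, orthogonal for the cup product.
Let $H^0(K_C)=W_1\oplus W_2$ be the induced splitting.
The derivative of the period map along $Z$ pairs $W_1$ and $W_2$ to zero,
so the span $W_1W_2\subset H^0(2K_C)$ of the products is conormal to $Z$.
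By Hopf's lemma $\dim W_1W_2\geq g-1$.
This exceeds the codimension of $Z$, a contradiction.
\end{proof}

\subsection{The diagonal}

Let $K_1,K_2$ be the two pullbacks of $K_C$ to $C\times C$, and let $\Delta$ be the diagonal.
Nef cones of such surfaces have been studied by Kouvidakis \cite{Ko} and others.
We need an estimate in terms of the gonality.

\begin{lemma}\label{diagonal}
Let $C$ be as in Theorem \ref{slope}.
Then $A=K_1+K_2-s\Delta$ is ample for every rational number $0<s\leq\sqrt{d}/2$.
\end{lemma}

\begin{proof}
Since $d\leq g$, we have $A^2=(2g-2)(4g-4-4s-s^2)>0$.
Also $A$ is positive on $\Delta$ and on the fibers $F_1,F_2$ of the two projections.
Take any other irreducible curve, and let $\Gamma$ be the reduced union of this curve and its transpose.
By symmetry and Nakai's criterion it suffices to show $A\cdot\Gamma>0$.

Let $n$ be the degree of $\Gamma$ over either factor.
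The endomorphism of the Jacobian induced by $\Gamma$ is symmetric, hence is multiplication by an integer $-v$.
So $\Gamma+v\Delta$ is linearly equivalent to a sum of pullbacks from the two factors, and $\Gamma\equiv(n+v)(F_1+F_2)-v\Delta$.
This gives
\[
\Gamma\cdot\Delta=2n+2gv,\qquad \Gamma^2=2n^2-2gv^2,\qquad (K_1+K_2)\cdot\Gamma=4n(g-1).
\]
If $v\leq0$, then $A\cdot\Gamma>0$ is clear.

Let $v>0$.
By the adjunction and Hurwitz formulas, $\Gamma^2+4n(g-1)\geq n(2g-2)$, that is,
\begin{equation}\label{eqn:valence}
gv^2\leq n^2+n(g-1).
\end{equation}
In particular $v\leq n$.
The effective divisors $\Gamma(p)+vp$, $p\in C$, are linearly equivalent and vary with $p$.
Hence $n+v\geq d$, and so $n\geq d/2$.
Now \eqref{eqn:valence} yields $v^2/n^2\leq1/g+2/d\leq3/d$.
Therefore
\[
s\,\Gamma\cdot\Delta\leq n(\sqrt{d}+\sqrt{3}\,g)<4n(g-1). \qedhere
\]
\end{proof}

\subsection{Jets along the diagonal}

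\begin{proof}[Proof of Theorem \ref{slope}]
Choose a rational number $s$ as in Lemma \ref{diagonal} with $\eta>6/s+12/s^2$.
Let $m$ be large and divisible, and put $j=sm$.

Let $\mathcal{U}\subset\Mgbar$ be the open substack of curves with at most one node.
Its complement has codimension $2$.
Let $\pi\colon\mathcal{C}\to\mathcal{U}$ be the universal curve and $\mathcal{I}$ the ideal of the diagonal in $\mathcal{C}\times_{\mathcal{U}}\mathcal{C}$.
Define $G$ as the direct image on $\mathcal{U}$ of $(\omega^m\boxtimes\omega^m)\otimes\sheaf/\mathcal{I}^j$.
There is a restriction map
\begin{equation}\label{eqn:Gauss}
\pi_*\omega^m\otimes\pi_*\omega^m\to G.
\end{equation}
It is surjective at $[C]$, because $H^1(C\times C,mA)=0$ by Serre vanishing.

We compute $c_1(G)$.
Let $\mathfrak{m}$ be the ideal of the locus of nodes in $\mathcal{C}$, so that $\Omega_\pi=\mathfrak{m}\omega$.
As $\mathfrak{m}$ is locally generated by a regular sequence, ${\rm Sym}^i\Omega_\pi=\mathfrak{m}^i\omega^i$ is torsion-free.
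The surjection ${\rm Sym}^i\Omega_\pi\to\mathcal{I}^i/\mathcal{I}^{i+1}$ is generically bijective, and is therefore an isomorphism.
The sheaf $\mathfrak{m}^i\omega^{2m+i}$ is flat over $\mathcal{U}$.
For $i\geq1$, its restriction to a nodal fiber is, modulo torsion,
the direct image of $\omega^{2m}\otimes K_{\widetilde{C}}^{i}$ from the normalization $\widetilde{C}$.
All components of $\widetilde{C}$ have positive genus, so this line bundle has no $H^1$.
Thus $G$ is a vector bundle, filtered with quotients $\pi_*(\mathfrak{m}^i\omega^{2m+i})$ for $0\leq i<j$.
Since $\sheaf/\mathfrak{m}^i$ has length $\binom{i+1}{2}$ along the locus of nodes,
\[
c_1(G)=\sum_{i=0}^{j-1}\left\{\lambda+\binom{2m+i}{2}\kappa-\binom{i+1}{2}\delta\right\}.
\]
Consequently
\begin{equation}\label{eqn:limit}
\lim_{m\to\infty}\frac{6}{j^3}\,c_1(G)=\Bigl(1+\frac{6}{s}+\frac{12}{s^2}\Bigr)\kappa-\delta,
\qquad\text{and}\qquad {\rm rk}\,G=O(m^2).
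\end{equation}

It remains to find a section.
Let $M\to\Mgbar$ be a finite cover by a smooth projective variety, and fix a rational number $\varepsilon>0$.
On the family over $M$ the class $\omega+\varepsilon\kappa$ is ample, since $\omega$ is nef and relatively ample.
Hence, for $m$ large and divisible, $\pi_*\omega^m\otimes\sheaf(\varepsilon m\kappa)$
is generated by global sections at the finitely many points of $M$ over $[C]$.
By \eqref{eqn:Gauss} the same holds for $G\otimes\sheaf(2\varepsilon m\kappa)$ on the preimage of $\mathcal{U}$.
The wedge product of ${\rm rk}\,G$ general sections vanishes at none of these points.
Push the closure of its zero divisor forward to $\Mgbar$.
We obtain an effective $\Q$-divisor avoiding $[C]$, of class
\[
\frac{6}{j^3}\bigl(c_1(G)+2\varepsilon m({\rm rk}\,G)\kappa\bigr).
\]
Taking $\varepsilon$ small and then $m$ large, we can make this class as close as we like to the limit in \eqref{eqn:limit}.
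Its difference from $(1+\eta)\kappa-\delta$ is then ample, and we add a general $\Q$-divisor in that ample class.
\end{proof}

We shall use the theorem in the following form.

\begin{corollary}\label{inequality}
Let $C$ be as in Theorem \ref{slope}, with $d\geq2\cdot10^8$.
Every family of stable curves over a smooth projective curve which has $C$ as a fiber satisfies
\[
\delta+9(\delta_1+\cdots+\delta_8)\leq1.001\,\kappa.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{slope} with $\eta=10^{-3}$ and remove the boundary components from the divisor.
What is left has class $a\lambda-\sum b_i\delta_i$ with $a=12(1+\eta)$ and $b_i\geq2+\eta$ for all $i$.
By Farkas and Popa \cite[Theorem 1.1]{F-P}, the closure of any effective divisor on $\Mg$ satisfies
\[
b_1\geq12b_0-a,\qquad b_i\geq(6i+18)b_0-(i+1)a\quad(2\leq i\leq9).
\]
Hence $b_1,\dots,b_8\geq12$.
The divisor has non-negative degree on the family.
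As $12\lambda=\kappa+\delta$, this reads $(1+\eta)\kappa\geq\sum(b_i-1-\eta)\delta_i$, which implies the assertion.
\end{proof}

\section{Singular fibers}\label{sec:fiber}

In this section and the next, $f\colon S\to B$ is a non-isotrivial fibration of a smooth projective surface in curves of genus $g\geq16$.
We assume that the reduced fibers have only nodes as singularities, and that $S$ is minimal with this property.
The symbols $\kappa,\delta,\delta_i$ stand for the degrees of these classes on a stable reduction, divided by the degree of the base change.
We put
\[
K=K_{S/B},\qquad D=\sum_F(F-F_{\red}),\qquad \Lambda=K-D,\qquad E=f_*\sheaf_S(K+\Lambda).
\]
A singular fiber is called \textit{simple} if it is reduced and has exactly one node.
We write $s$ for the number of singular fibers and $s_1$ for the number of simple ones.

\subsection{Normal crossing models}\label{ssec:model}

A component of a fiber $F$ is called a \textit{vertex} if $\Lambda$ has positive degree on it.
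The other components are smooth rational curves of self-intersection $\leq-2$, and they form chains.
A maximal chain which meets the rest of $F$ in a single point is a \textit{tail}.
The remaining maximal chains, and the nodes of $F_{\red}$ with both branches on vertices, are the \textit{edges}.
The vertices and edges form a connected graph.
For a vertex $C_v$, let $m_v$ be its multiplicity in $F$, $h_v$ its geometric genus, and $n_v$ its valence in this graph.

Consider a tail attached to $C_v$, and let $r\geq2$ be the absolute value of the determinant of its intersection matrix.
Its free end has multiplicity $m_v/r$; in particular, vertices of multiplicity $1$ carry no tails.
The divisor $\Lambda$ has degree $-1$ on the free end and $0$ on the other curves of the tail.
Let $\Xi$ be the $\Q$-divisor supported on the tail which has these same degrees.
It is effective, with coefficient $1/r$ on the curve meeting $C_v$ and at most $1-1/r$ on the free end.
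Therefore
\begin{equation}\label{eqn:tail}
\Xi^2\geq-(1-1/r),\qquad \Xi\cdot D=-\Xi\cdot F_{\red}=1-1/r.
\end{equation}
Put $\omega=\Lambda-\sum\Xi$, the sum being over all tails.
This $\Q$-divisor has degree $0$ on tails and edges, and
\begin{equation}\label{eqn:xv}
x_v:=\omega\cdot C_v=2h_v-2+n_v+\sum_{\text{tails at }v}(1-1/r).
\end{equation}
We have $x_v\geq0$: this is clear if $n_v\geq1$, while $m_vx_v=2g-2$ if $n_v=0$.
Set $w_v=m_vx_v$.

We recall how the stable reduction is obtained (cf.~\cite[III.10]{BHPV}, \cite{Ta}).
Make a base change whose ramification indices are divisible by the multiplicities of the corresponding fiber, and normalize.
The fibers become reduced and nodal, and the relative dualizing sheaf is the pullback of $\Lambda$.
Over the normalization of $C_v$ lies a cyclic cover of degree $m_v$, possibly disconnected.
It is ramified with index $r$ at each tail, and otherwise only over the edges.
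To get the stable model one contracts the curves over the tails, over the edges, and over the vertices with $x_v=0$.
By uniqueness of the relative Zariski decomposition, $\omega$ and the dualizing sheaf of the stable model have the same pullback.
Hence $\omega$ is nef, $\omega^2=\kappa>0$, and $w_v$ is the degree of the dualizing sheaf of the stable fiber on the part lying over $C_v$.

\begin{lemma}\label{attach}
Let $m_v\geq2$, and suppose that $l_v\geq1$ edges join $v$ to vertices of multiplicity $1$.
Then $w_v\geq l_v$ and $x_v\geq1/6$.
Each of these edges gives one node of the stable fiber, and this node contributes at least $1/m_v$ to $\delta$.
\end{lemma}

\begin{proof}
Let $1=a_0,a_1,\dots,a_p=m_v$ be the multiplicities along such an edge, including its two ends.
Consecutive ones are coprime, since their greatest common divisor is constant along the edge.
So the cyclic cover over $C_v$ is totally ramified at this edge, and is connected.
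If it has genus $h$, and $n$ points lie over the edges at $v$, then $w_v=2h-2+n$.
For $h\geq1$ we get $w_v\geq n\geq l_v$.
For $h=0$ the cover has exactly two branch points, whereas the tails and edges mark at least three points on the normalization of $C_v$.
One of these points is unbranched.
It belongs to a further edge, so $n\geq l_v+2$, and again $w_v\geq l_v$.

Thus $x_v>0$, and the least positive value of \eqref{eqn:xv} with $n_v\geq1$ is $1/6$.
The contribution of the edge to $\delta$ is $\sum1/(a_ia_{i+1})$, which is a positive integer divided by $a_0a_p=m_v$.
\end{proof}

\subsection{The degree of $E$}

Let $S\to S_0$ be the contraction to the relatively minimal model.
For a singular fiber $F$ define
\[
\alpha_F=\sum_v(m_v-1)x_v,\qquad \beta_F=\sum_{\text{tails}}(1-1/r),\qquad \gamma_F=\sum_{m_v\geq2}x_v.
\]
Let $\nu_F$ be the number of nodes of $F_{\red}$ minus the number of components of $F$ contracted in $S_0$.
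Equivalently,
\begin{equation}\label{eqn:nu}
\nu_F=b_1(\text{graph of }F)+\#\{\text{components of }F\text{ not contracted in }S_0\}-1\geq0.
\end{equation}
We write $\alpha,\beta,\gamma,\nu$ for the sums over all singular fibers.
Note that $\alpha=\omega\cdot D$.

\begin{proposition}\label{degree E}
We have $12\deg E\geq13\kappa+\nu+\gamma+7\alpha-5\beta$.
\end{proposition}

\begin{proof}
By \eqref{eqn:tail}, $\Lambda^2\geq\kappa-\beta$ and $\Lambda\cdot D=\alpha+\beta$.
Put $\chi=\deg f_*K$.
The sheaf $R^1f_*\sheaf_S(K+\Lambda)$ is torsion, so Riemann--Roch gives
\begin{equation}\label{eqn:RR}
\deg E\geq\chi+\tfrac12\Lambda\cdot(K+\Lambda)\geq\chi+\kappa+\tfrac12(\alpha-\beta).
\end{equation}

Let $K_0$ be the pullback of $K_{S_0/B}$.
Noether's formula reads $12\chi=K_0^2+e$,
where $e$ is the sum over the fibers of $S_0$ of the amounts by which their Euler numbers exceed $2-2g$.
The Euler number of $F_{\red}$ equals its number of nodes minus $\Lambda\cdot F_{\red}$, and $2-2g=-\Lambda\cdot F$.
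Hence $e=\nu+\Lambda\cdot D=\nu+\alpha+\beta$.

Now write $K_0=\omega+V$, where $V=D+\sum\Xi-K_{S/S_0}$ is vertical.
The direct image of $V$ in $S_0$ is effective, and $-V$ has non-negative degree on the contracted curves.
So $V\geq0$ by the negativity lemma.
The coefficient of $V$ on a vertex is an integer.
We claim that it is positive when $m_v\geq2$ and $x_v>0$.
Indeed, it equals $m_v-1$ if $C_v$ is not contracted, and otherwise $V\cdot C_v=-x_v<0$.
Since $K_0$ is nef on the fibers,
\[
K_0^2\geq K_0\cdot\omega=\kappa+V\cdot\omega\geq\kappa+\gamma.
\]
Thus $12\chi\geq\kappa+\gamma+\nu+\alpha+\beta$, and we substitute this in \eqref{eqn:RR}.
\end{proof}

\subsection{A local inequality}

Let $\delta_F^+$ be the contribution of $F$ to $\delta+9(\delta_1+\cdots+\delta_8)$, and put
\[
\tau_F=\nu_F+\gamma_F+\tfrac{11}{2}\alpha_F-5\beta_F.
\]
For a simple fiber we have $\tau_F=1$ and $\delta_F^+\geq1$.
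All other singular fibers do better.

\begin{proposition}\label{local}
If $F$ is singular and not simple, then $\tau_F+10\delta_F^+\geq12$.
\end{proposition}

\begin{proof}
Suppose first that all vertices have multiplicity $1$.
There are no tails, and the multiplicities along an edge form a convex sequence, so $F$ is reduced.
It has at least two nodes, whence $\delta_F^+\geq2$ and $\tau_F=\nu_F\geq0$.

Otherwise, consider the subgraph spanned by the vertices of multiplicity $\geq2$.
Let $P$ be a connected component of it.
Let $l$ be the number of edges leaving $P$, and put $w=\sum_{v\in P}w_v$.
Then $w\geq l$ by Lemma \ref{attach}.
Denote by $c(P)$ the contribution to $\tau_F-\nu_F+10\delta_F^+$ of the vertices of $P$, their tails, and the $l$ outgoing edges.

By \eqref{eqn:xv}, the tails at $v$ contribute at most $x_v+2-n_v$ to $\beta_F$.
So $v$ and its tails contribute at least
\[
\tfrac12(11m_v-19)x_v+5(n_v-2)=\tfrac34w_v+\tfrac{19}{4}\Bigl(1-\frac{2}{m_v}\Bigr)w_v+5(n_v-2).
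\]
As $P$ is connected, $\sum_{v\in P}(n_v-2)\geq l-2$.
By Lemma \ref{attach}, $w_v$ is at least the number of outgoing edges at $v$, and each of them adds at least $10/m_v$.
Since $\frac{19}{4}(1-2/m)+10/m\geq\frac{19}{4}$, we obtain
\begin{equation}\label{eqn:piece}
c(P)\geq\tfrac34w+\tfrac{19}{4}l+5(l-2).
\end{equation}
We distinguish four cases.

If $l=0$, then $w=2g-2\geq30$ and $c(P)>12$.

If $l\geq3$, then $c(P)>12$ by \eqref{eqn:piece}.

If $l=2$, then $c(P)\geq11$.
Moreover $\nu_F\geq1$ by \eqref{eqn:nu}.
For either the two outgoing edges end at the same vertex, and the graph has a cycle,
or they end at two vertices of multiplicity $1$.
Such vertices survive in $S_0$, because $S\to S_0$ only blows up singular points of fibers.

If $l=1$, the outgoing edge gives a separating node of the stable fiber.
It cuts off a curve of genus $h\geq1$, where $w=2h-1$.
For $h\geq9$, \eqref{eqn:piece} gives $c(P)>12$.
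For $h\leq8$, let $m$ be the multiplicity of the vertex $v\in P$ on this edge.
The node contributes at least $10/m$ to $\delta_F^+$, and $x_v\geq1/6$.
Hence
\[
c(P)\geq\frac{11m-19}{12}-5+\frac{100}{m}\geq2\sqrt{\frac{1100}{12}}-\frac{79}{12}>12.
\]

In every case $c(P)>0$ and $c(P)+\nu_F\geq12$.
Different components $P$ have different outgoing edges, so the assertion follows.
\end{proof}

\section{Quadratic differentials vanishing at the nodes}\label{sec:conormal}

We keep the notation of \S\ref{sec:fiber} and assume that
\begin{equation}\label{eqn:assumption}
s_1\leq\tfrac{10}{9}\kappa,\qquad\text{and the general fiber has gonality}\geq\tfrac38(g-1).
\end{equation}
We begin by showing that a curve through many nodes has large degree.

\begin{lemma}\label{horizontal}
Let $R$ be an effective horizontal divisor on $S$ which passes through the nodes of $s_R$ simple fibers.
Then $\omega\cdot R\geq\frac35s_R$.
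\end{lemma}

\begin{proof}
Since $\omega$ is nef, we may assume that $R$ is reduced.
Put $\rho=\omega\cdot R$.
Choose a base change $B'\to B$, of degree $e$ say, which yields stable reduction and is unramified at the simple fibers.
Let $S'$ be the minimal resolution of the stable model, and put $\omega'=K_{S'/B'}$.
Let $R'\subset S'$ be the reduced horizontal curve induced by $R$.
Then $\omega'^2=e\kappa$ and $\omega'\cdot R'=e\rho$.

The map $R'\to B'$ is not \'etale at any point where $R'$ passes through a node of a fiber.
Its different therefore has degree at least $es_R$.
By adjunction, $R'^2+\omega'\cdot R'\geq es_R$.
The Hodge index theorem gives $R'^2\leq e\rho^2/\kappa$, so
\[
\rho^2/\kappa+\rho\geq s_R.
\]
If $\rho<\frac35s_R$, then $\rho^2/\kappa<\frac25s_R$ by \eqref{eqn:assumption}, which is a contradiction.
\end{proof}

\begin{proposition}\label{conormal}
Let $\mathcal{N}\subset E$ be a subsheaf of rank $k$ whose local sections vanish at the nodes of the simple fibers.
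Then
\[
(2g-2)\deg\mathcal{N}\leq k\bigl(2\kappa+\alpha-\tfrac35s_1\bigr)-\tfrac{3}{32}(k-1)\kappa.
\]
\end{proposition}

\begin{proof}
Let $\mathcal{N}'$ be a step of the Harder--Narasimhan filtration of $\mathcal{N}$, and let $\mu$ be its minimal slope.
The image of $f^*\mathcal{N}'\to\sheaf_S(K+\Lambda)$ has the form $I\otimes\sheaf_S(K+\Lambda-R-V)$.
Here $R\geq0$ is horizontal, $V\geq0$ is vertical, and $I$ is the ideal of a finite scheme.
Put
\[
L=K+\Lambda-R-V-\mu F.
\]
Since $\omega\cdot(K+\Lambda)=2\kappa+\alpha$, we have
\begin{equation}\label{eqn:mu}
(2g-2)\mu=2\kappa+\alpha-\omega\cdot(L+R+V).
\end{equation}

The node of each simple fiber lies on $R$, on $V$, or in the zero locus of $I$.
Let $s_L$ be the number of these nodes which lie on neither $R$ nor $V$.
Each component of a simple fiber has $\omega$-degree $\geq1$.
Together with Lemma \ref{horizontal}, this gives
\begin{equation}\label{eqn:fixed}
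\omega\cdot(R+V)\geq\tfrac35(s_1-s_L).
\end{equation}
If $\mathcal{N}'$ has rank $1$, then $L\equiv0$ and $s_L=0$.
So $(2g-2)\mu\leq2\kappa+\alpha-\frac35s_1$ in this case.

Suppose that $\mathcal{N}'$ has rank $\geq2$.
Then the moving part on a general fiber has positive dimension.
By \eqref{eqn:assumption}, $L\cdot F=x(2g-2)$ with $x\geq3/16$.
The twist of $\mathcal{N}'$ by a $\Q$-divisor of degree $-\mu$ is nef.
Hence, on a resolution of $I$, the pullback of $L$ minus the divisor cut out by $I$ is nef.
Taking its square we find $L^2\geq s_L$.
Since $(L-x\omega)\cdot F=0$, we also have $(L-x\omega)^2\leq0$.
Therefore
\[
\omega\cdot L\geq\frac{x}{2}\kappa+\frac{s_L}{2x}.
\]
Adding \eqref{eqn:fixed}, we get
\[
\omega\cdot(L+R+V)-\tfrac35s_1\geq\frac{x}{2}\kappa+\Bigl(\frac{1}{2x}-\frac35\Bigr)s_L.
\]
If $x\leq5/6$, the right hand side is at least $x\kappa/2\geq\frac{3}{32}\kappa$.
If $x>5/6$, we use $s_L\leq\frac{10}{9}\kappa$ to bound it from below by
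\[
\Bigl(\frac{x}{2}+\frac{5}{9x}-\frac23\Bigr)\kappa\geq\frac{\sqrt{10}-2}{3}\,\kappa>\tfrac{3}{32}\kappa.
\]
By \eqref{eqn:mu}, it follows that $(2g-2)\mu\leq2\kappa+\alpha-\frac35s_1-\frac{3}{32}\kappa$.

So this last bound holds for all the $k$ slopes of $\mathcal{N}$, counted with multiplicity, except possibly the first.
Summing over the slopes proves the proposition.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $g\geq10^9$, and let $Z\subset\Mg$ be irreducible of dimension $N$ and codimension $k\leq(g-1)/4$.
By Lemma \ref{very general}, a very general curve in $Z$ has no automorphisms, has a Jacobian of Picard number $1$, and has gonality
\[
d\geq\tfrac38(g-1)\geq2\cdot10^8.
\]
Let $Y$ be a smooth projective model of $Z$ with a morphism to the coarse moduli space of stable curves.
The pullback of $\kappa$ to $Y$, still denoted by $\kappa$, is semiample and big.
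The proof has three steps.

\begin{enumerate}
\item On a sufficiently general curve $B\subset Y$, we compare the cotangent bundle of $Y$ with the bundle $E$ of \S\ref{sec:fiber}.
\item From the results of \S\ref{sec:divisor}--\S\ref{sec:conormal} we deduce $K_Y\cdot B\geq\kappa\cdot B/500$.
\item We apply this to complete intersection curves on minimal models and conclude that $K_Y$ is big.
\end{enumerate}

\subsection{The cotangent bundle}\label{ssec:cotangent}

The generic point of $Y$ carries a curve, since there are no automorphisms.
Spread out its minimal normal crossing models over the divisors of bad reduction.
This gives an open set $Y_0\subset Y$ with complement of codimension $\geq2$, a smooth divisor $\Sigma\subset Y_0$,
and a flat projective family $f\colon\mathcal{X}\to Y_0$ with the following properties.
The variety $\mathcal{X}$ is smooth, and the singular fibers are exactly those over $\Sigma$.
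Near a point of such a fiber, a local equation of $\Sigma$ pulls back to a monomial $x^ay^b$,
where $x,y$ and the remaining coordinates of $Y$ form a coordinate system on $\mathcal{X}$.
Finally, the fibers are minimal in the sense of \S\ref{sec:fiber}.

Call a smooth projective curve $B\subset Y_0$ \textit{admissible} if it meets $\Sigma$ transversally and passes through a very general point.
For such a curve, $S=f^{-1}(B)\to B$ is a fibration as in \S\ref{sec:fiber}, with $s=\Sigma\cdot B$ and $\kappa=\kappa\cdot B$.
On $S$ we have the exact sequence of vector bundles
\[
0\to f^*\Omega_Y(\log\Sigma)|_S\to\Omega_{\mathcal{X}}(\log f^{-1}\Sigma)|_S\to\sheaf_S(\Lambda)\to0.
\]
Tensor it with $K$ and push forward.
Since $R^1f_*K=\sheaf_B$, the connecting homomorphism is a map
\[
\varphi\colon E\to\Omega_Y(\log\Sigma)|_B.
\]
At a general point it is the codifferential of $Y\to\Mg$, so it is generically surjective.
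Its kernel $\mathcal{N}$ has rank $k$, and
\begin{equation}\label{eqn:adjunction}
K_Y\cdot B+s\geq\deg E-\deg\mathcal{N}.
\end{equation}

Near a simple fiber the family is stable, and the map $Y_0\to\Mgbar$ is transversal to the boundary.
There $\varphi$ is the pullback of logarithmic forms, under the usual identification $\Omega_{\Mgbar}(\log\delta)=\pi_*\omega^2$.
Under this identification, the residue along the boundary is the value of a quadratic differential at the node.
Hence the local sections of $\mathcal{N}$ vanish at the nodes of the simple fibers.

\subsection{The degree of the canonical divisor}

\begin{proposition}\label{moving}
Every admissible curve $B$ satisfies $K_Y\cdot B\geq\kappa\cdot B/500$.
\end{proposition}

\begin{proof}
Corollary \ref{inequality} gives
\begin{equation}\label{eqn:global}
\sum_F\delta_F^+\leq1.001\,\kappa.
\end{equation}
In particular \eqref{eqn:assumption} holds, and Proposition \ref{conormal} applies to $\mathcal{N}$.
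As $k\leq(g-1)/4$ and $\frac{61}{32}\kappa+\alpha-\frac35s_1\geq0$, it yields
\[
\deg\mathcal{N}\leq\frac18\Bigl(\frac{61}{32}\kappa+\alpha-\frac35s_1\Bigr)+\frac{3\kappa}{64(g-1)}
\leq\frac18\bigl(1.91\,\kappa+\alpha-0.6\,s_1\bigr).
\]
Combining this with \eqref{eqn:adjunction} and Proposition \ref{degree E}, we obtain
\[
12\,K_Y\cdot B\geq10.135\,\kappa+0.9\,s_1+\sum_F(\tau_F-12),
\]
where $F$ runs over the singular fibers.
By \eqref{eqn:global}, $10.135\,\kappa\geq0.024\,\kappa+10.1\sum_F\delta_F^+$.
Hence
\[
12\,K_Y\cdot B\geq0.024\,\kappa+0.9\,s_1+\sum_F\bigl(\tau_F+10.1\,\delta_F^+-12\bigr).
\]
The summand of a simple fiber is at least $-0.9$.
The other summands are non-negative by Proposition \ref{local}.
Therefore $12\,K_Y\cdot B\geq0.024\,\kappa$.
\end{proof}

\subsection{Bigness}

Let $t>0$ be a rational number for which $K_Y+t\kappa$ is big.
Choose a general $\Q$-divisor $H\sim_{\Q}t\kappa$, so that $(Y,H)$ is klt.
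By \cite{BCHM}, a klt pair with big log canonical divisor has a minimal model $Y\dashrightarrow Y'$.
The inverse of this map contracts no divisor.
The log canonical divisor $P$ of $Y'$ is nef, and $P^N=\vol(K_Y+t\kappa)$.

Outside a subset of codimension $\geq2$, the variety $Y'$ is identified with an open subset of $Y_0$.
Let $A$ be an ample $\Q$-divisor on $Y'$.
A very general complete intersection curve $B$ of large multiples of $A$ lies in this open subset and is admissible.
By Proposition \ref{moving},
\[
P\cdot B=(K_Y+t\kappa)\cdot B\geq\kappa\cdot B/500.
\]
On a common resolution of $Y$ and $Y'$ this says $500\,P\cdot A^{N-1}\geq\kappa\cdot A^{N-1}$.
Let $A$ tend to $P$, and apply the Khovanskii--Teissier inequality \cite[\S1.6]{La} to the nef classes $\kappa$ and $P$:
\[
500\,P^N\geq\kappa\cdot P^{N-1}\geq(\kappa^N)^{1/N}(P^N)^{(N-1)/N}.
\]
Thus $\vol(K_Y+t\kappa)\geq500^{-N}\kappa^N$ for every rational $t>0$ at which this volume is nonzero.
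The volume is a continuous function of $t$ \cite[\S2.2]{La}, and it is nonzero for large $t$.
So the bound holds for all $t\geq0$, and in particular
\[
\vol(K_Y)\geq500^{-N}\kappa^N>0.
\]
Therefore $Z$ is of general type.
A uniruled variety is not of general type, so a uniruled subvariety of $\Mg$ has codimension at least $g/4$.
This finishes the proof. \qed

\end{document}
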